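\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\W}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\title[The cohomological equation without bunching]{The cohomological equation without bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Given a diffeomorphism $f$ of a closed connected manifold $M$ and a function $\phi\colon M\to\RR$, the {\em cohomological equation}
\begin{equation}\label{e=coh}
\phi=\Phi\circ f-\Phi+c
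\end{equation}
asks for a {\em transfer function} $\Phi$ and a constant $c$. In applications one often finds a continuous solution first and must then show that it is smooth. For Anosov diffeomorphisms, smooth data always give smooth solutions \cite{LMM,J}. We study the same question when $f$ is {\em partially hyperbolic}: there is an invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ contracted, $E^u$ expanded, and $E^c$ of intermediate behavior.

The bundles $E^s$ and $E^u$ integrate to foliations $\W^s$ and $\W^u$. A path made of finitely many arcs in their leaves is an {\em $su$-path}, and $f$ is {\em accessible} if such paths join all pairs of points. Along a leaf, the increments of a continuous solution are given by a convergent series in $\phi$. Adding these series around a closed $su$-path gives the {\em periodic cycles functional} of Katok and Kononenko \cite{KK}. The basic result in this setting is due to Wilkinson.

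\begin{theorem}[{\cite[Theorem A]{W}}]\label{t=W}
Let $f$ be $C^1$, partially hyperbolic and accessible, and let $\phi$ be H\"older continuous.

{\bf I.} Equation \eqref{e=coh} has a continuous solution exactly when the periodic cycles functional of $\phi$ vanishes.

{\bf II.} Continuous solutions are H\"older continuous.

{\bf III.} If $f$ is $C^2$, center bunched and volume-preserving, then each measurable solution agrees almost everywhere with a continuous one.

{\bf IV.} If $f$ and $\phi$ are $C^k$, $k\ge2$, and $f$ is strongly $r$-bunched with $r<k-1$ or $r=1$, then continuous solutions are $C^r$.
\end{theorem}

Strong $r$-bunching requires, among other things, that the $r$th powers of the center rates and of their inverses be dominated by the stable and unstable rates. Part IV therefore yields a $C^\infty$ solution only when every center Lyapunov exponent of every invariant measure vanishes. One periodic point with a nonzero center exponent caps the regularity that it provides, however smooth the data. When $\dim E^c=1$, center bunching is automatic, but strong $1$-bunching is not, so part IV need not give even one derivative.

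Our main result removes the bunching hypothesis when the center is one-dimensional.

\begin{main}\label{t=main}
Let $f$ be a $C^\infty$ accessible partially hyperbolic diffeomorphism with $\dim E^c=1$, and let $\phi$ be $C^\infty$. Then every continuous solution of \eqref{e=coh} is $C^\infty$.
\end{main}

We assume neither dynamical coherence nor transitivity, and the dimensions of $E^s$ and $E^u$ are arbitrary. Accessibility is $C^1$ open and $C^\infty$ dense when $\dim E^c=1$ \cite{Di,BHHTU}. Thus the theorem applies to an open and dense set of such diffeomorphisms, and to every accessible one on a $3$-manifold. With parts I and III of Theorem~\ref{t=W} it gives:

\begin{corollary}
Let $f$ and $\phi$ be as in Theorem~\ref{t=main}. Then \eqref{e=coh} has a $C^\infty$ solution if and only if the periodic cycles functional of $\phi$ vanishes. In particular, the functions smoothly cohomologous to constants form a closed subspace of $C^\infty(M)$. If $f$ preserves volume, every measurable solution agrees almost everywhere with a $C^\infty$ one.
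\end{corollary}

We do not know whether Theorem~\ref{t=main} holds for $\dim E^c\geq2$. In that generality we prove that smoothness is an all-or-nothing property, again without bunching.

\begin{main}\label{t=prop}
Let $f$ be a $C^\infty$ accessible partially hyperbolic diffeomorphism, with center of any dimension, and let $\phi$ be $C^\infty$. A continuous solution of \eqref{e=coh} that is $C^\infty$ on a nonempty open set is $C^\infty$ on $M$.
\end{main}

At the end of \cite{W}, Wilkinson asks whether $C^r$ data, accessibility and $r$-bunching force a continuous solution to be $C^r$, or at least $C^{r-\eps}$ for every $\eps>0$. The answer is no, so Theorem~\ref{t=main} has no lossless analogue in finite smoothness.

\begin{main}\label{t=loss}
For every integer $r\ge1$ there are a $C^\infty$ accessible, strongly $r$-bunched diffeomorphism of $\TT^3$ and a $C^r$ function $\phi$ for which \eqref{e=coh} has a continuous solution that is not $C^{r-1/6}$.
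\end{main}

The earlier work closest to ours is the following.
\begin{itemize}
\item Katok and Kononenko \cite{KK} obtained smooth solutions for locally accessible systems with smooth bundles $E^s$ and $E^u$. De la Llave \cite{dlL} also worked under regularity assumptions on these bundles.
\item Veech \cite{V} treated toral automorphisms, and Dolgopyat \cite{D} compact group extensions. Their examples of loss of regularity are not accessible.
\item As far as we know, part IV of Theorem~\ref{t=W} has remained the best general result. It is quoted in this form by Li and Shi \cite{LS}, who study jointly integrable systems, and used in the rigidity theory of Leguil, Xu and Zhang \cite{LXZ}.
\item Tsujii and Zhang \cite{TZ} and Eskin, Potrie and Zhang \cite{EPZ} study nonintegrability in dimension three through polynomial behavior along strong leaves. We do not use their results, but Proposition~\ref{p=order} reflects the same principle.
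\end{itemize}

\section{Techniques in the proof of Theorem~\ref{t=main}}

The proof in \cite{W} moves jets of $\Phi$ by holonomies between center manifolds, and bunching is what makes those holonomies smooth enough. We move finite differences of $\Phi$ instead, and argue by contradiction.

If $\Phi$ is not smooth, its high-order differences in the center direction, suitably normalized, have a nonzero limit along some sequence of points and scales. We call this limit a {\em profile}. As the points slide along stable or unstable leaves, the profile varies smoothly and cannot vanish to infinite order (Sections~\ref{s=diff} and~\ref{s=proof}). To compare nearby leaves we interpolate on a grid of them, a device taken from Journ\'e \cite{J}.

A small $su$-quadrilateral that fails to close would translate the profile while hardly changing it. So each point carrying a nonzero profile lies on a hypersurface tangent to $E^s\oplus E^u$.

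The profile may have zeros, and we must continue this hypersurface across them. For that we show that smoothness propagates along stable leaves, much as in Hartogs' extension lemma (Section~\ref{s=prop}). The same argument proves Theorem~\ref{t=prop}. The continued hypersurface contains a whole accessibility class, which is the contradiction.

\section{Partial hyperbolicity and polynomial approximation}

Until Section~\ref{s=loss}, $f$ and $\phi$ are $C^\infty$, $f$ is accessible, and $\Phi$ is a continuous solution of \eqref{e=coh}. We absorb $c$ into $\phi$. Fix a smooth metric and constants $\tau<1<\mu$ such that $\|Tf^{\pm1}\|\le\mu$ and
\[
\nu(x):=\|Tf|_{E^s(x)}\|\le\tau\min\{1,m(Tf|_{E^c(x)})\},
\]
where $m$ denotes the conorm, and such that the same holds for $f^{-1}$ and $E^u$. Each statement about $\W^s$ below has a counterpart for $\W^u$, obtained by replacing $f$ with $f^{-1}$.

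\subsection{Notation}
Put $\nu_n(x)=\prod_{k<n}\nu(f^kx)$ and $E^{cu}=E^c\oplus E^u$. For a small fixed $r_0$, let $B^s(x)$ be the closed ball of radius $r_0$ about $x$ in $\W^s(x)$, and $\W^s_\loc(x)$ the open ball of radius $10r_0$. In Sections~\ref{s=prop} and~\ref{s=diff} we write $x_k=f^kx$. Constants in $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on orders of differentiation or approximation, but never on base points or scales. We write $\Delta_vu(z)=u(z+v)-u(z)$.

\subsection{Standard facts}
We use the following; see \cite{HPS,PSW} for the first two.

(F1) The invariant bundles and the local stable holonomies are $\theta$-H\"older, for some $\theta\in(0,1]$. Local stable leaves are uniformly $C^\infty$ and vary continuously in the $C^\infty$ topology. A $C^1$ curve tangent to $E^s$ lies in a stable leaf.

(F2) $D^jf^{\pm n}=O(\mu^{jn})$, and every derivative of $f^n|_{\W^s_\loc(x)}$ is $O(\nu_n(x))$. Since $\Phi(y)-\Phi(x)=\sum_{k\ge0}(\phi(f^kx)-\phi(f^ky))$ on $\W^s(x)$, the function $\Phi$ is uniformly $C^\infty$ along stable leaves.

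(F3) On a ball, $\|g\|_{C^j}\lesssim\|g\|_{C^0}^{1-j/J}\|g\|_{C^J}^{j/J}$ for $j\le J$.

(F4) (Campanato \cite{C}.) Suppose that for every $K$ a function is within $O(\rho^K)$, on each small ball of radius $\rho$, of a polynomial whose degree is bounded in terms of $K$. Then it is $C^\infty$.

(F5) (Journ\'e \cite{J}.) A function that is uniformly $C^\infty$ along two transverse continuous foliations with uniformly $C^\infty$ leaves is $C^\infty$.

Weights $c_i$ at points $w_i\in\RR^q$ {\em annihilate} a polynomial $P$ if $\sum c_iP(w_i)=0$.

\begin{lemma}\label{l=weights}
Let bounded weights $c_i^0$, at boundedly many points $w_i^0$ of a bounded set, annihilate the polynomials of degree $<N_0$. Append, with weight zero, a fixed unisolvent set for these polynomials. For $w=(w_i)$ near $w^0$ there are weights $c_i(w)$ at the points $w_i$ that annihilate the same polynomials, have bounded derivatives in $w$, and satisfy $c_i(w^0)=c_i^0$.
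\end{lemma}

\begin{proof}
Let $I_w$ be Lagrange interpolation at the displaced unisolvent set, and define $\sum c_i(w)u(w_i)=\sum c_i^0(u-I_wu)(w_i)$.
\end{proof}

\section{Propagation of smoothness: proof of Theorem~\ref{t=prop}}\label{s=prop}

Put $\eta=\theta/4$. For small $\ell$ let $L=\ell^{1-\eta}$, so that $L^{1+\theta}\le\ell^{1+2\eta}$. Suppose given, for each $\ell$, a family of smooth maps
\[
s\mapsto(\gamma(s),h(s))\in\RR^q\times\RR,\qquad |s|\le L,
\]
with uniform bounds on the derivatives of each order $\ge0$, and with $D\gamma=O(L^\theta)$. Assume that the points $\gamma(0)/\ell$ are bounded and become dense in the unit ball as $\ell\to0$.

We say that $h$ is {\em nearly polynomial for $|s|\le a$} if for every $K$ there is a polynomial $P$, of degree bounded in terms of $K$, such that
\[
h(s)=P(s,\gamma(s))+O(\ell^K)\qquad(|s|\le a)
\]
for all members of the family. Such a $P$ is $O(\sup|h|+\ell^K)$ where $|s|\lesssim a$ and $|w|\lesssim\ell$.

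\begin{lemma}\label{l=extend}
If $h$ is nearly polynomial for $|s|\le\ell$, then it is nearly polynomial for $|s|\le L$.
\end{lemma}

\begin{proof}
Write $s=L\xi$. For $j\ge1$, the $j$th derivatives in $\xi$ of $\gamma/\ell$ and of $h$ are $O(\ell^{\eta j})$. Fix $J$, and take $P$ as in the hypothesis with $K\ge2\eta J$. Choose members $(\gamma_i,h_i)$ such that the points $\gamma_i(0)/\ell$ are close to a fixed unisolvent set for the degree of $P$. Let $Q_s(w)$ be the polynomial of that degree with $Q_s(\gamma_i(s))=h_i(s)$. As a polynomial in $w/\ell$, it has coefficients whose $j$th derivatives in $\xi$ are $O(\ell^{\eta j})$.

For any member of the family, put $g(\xi)=h(s)-Q_s(\gamma(s))$. Then $D^Jg=O(\ell^{\eta J})$. On $|\xi|\le\ell^\eta$ we have $g=O(\ell^K)$, because interpolation reproduces $P(s,\cdot)$. The Taylor polynomial of $g$ of degree $J-1$ is thus $O(\ell^{2\eta J})$ on this small ball, and so $O(\ell^{\eta J})$ on the unit ball. Hence $g=O(\ell^{\eta J})$ on the unit ball. Replacing the coefficients of $Q_s$ by their Taylor polynomials in $\xi$ costs another $O(\ell^{\eta J})$. Since $J$ is arbitrary, the lemma follows.
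\end{proof}

\begin{proof}[Proof of Theorem~\ref{t=prop}]
By accessibility and symmetry, it is enough to show that if $\Phi$ is smooth near $x$, then it is smooth near each $y\in B^s(x)$. The estimates below are uniform under small changes of this pair.

For small $\rho$ put $\rho_k=\rho\prod_{j<k}\min\{1,m(Tf|_{E^c(x_j)})\}$. Let $p\asymp\log(1/\rho)$ be an integer with $\mu^p\le\rho^{-\eta/4}$, and let $n$ be the first multiple of $p$ with $\tau^n\le\rho^2$. Then $n/p$ is bounded, $\rho^C\le\rho_k\le\rho$ for $k\le n$, and $d(x_n,y_n)=O(\rho\rho_n)$.

Call $k$ {\em good} if, on a ball of radius $\asymp\rho_k$, the function $\Phi\circ\exp_{x_k}$ is within $O(\rho^K)$ of a polynomial of bounded degree, for every $K$. Time $0$ is good.

Suppose $k$ is good. Use coordinates $(s,w)\in E^s(x_k)\times E^{cu}(x_k)$, and apply Lemma~\ref{l=extend} with $\ell\asymp\rho_k$ to the stable leaves $w=\gamma(s)$ and the values $h$ of $\Phi$ on them. The approximation extends to the box $|s|\le L$, $|w|\le\ell/2$.

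The map $f^{-p}$ sends a ball of radius $\asymp\rho_{k+p}$ about $x_{k+p}$ into this box. Indeed, its linear part stretches $E^s$ by at most $\mu^p\ll L/\ell$ and $E^{cu}$ by $O(\rho_k/\rho_{k+p})$, and its nonlinear part is $O(\mu^{2p}\rho_k^2)=o(\rho_k)$. On this ball
\[
\Phi=\Phi\circ f^{-p}+\sum_{j=1}^p\phi\circ f^{-j}.
\]
By (F2), the maps $f^{-p}$ and $\phi\circ f^{-j}$ agree there with Taylor polynomials up to any power of $\rho$. So $k+p$ is good.

Therefore $n$ is good. For large $C'$, independent of $K$, the map $f^n$ sends $B(y,\rho^{C'})$ into the ball at $x_n$ just obtained. The identity $\Phi=\Phi\circ f^n-\sum_{j<n}\phi\circ f^j$ and (F2) now give polynomial approximations of $\Phi$ on $B(y,\rho^{C'})$, to any power of $\rho$. By (F4), $\Phi$ is smooth near $y$.
\end{proof}

\subsection{Extension of plaques}
{\em From now on, $\dim E^c=1$.} A {\em plaque} is a $C^\infty$ hypersurface tangent to $E^s\oplus E^u$. By Peano's theorem and (F1), a plaque contains neighborhoods of each of its points in the stable and unstable leaves of that point. So near one of its points, a plaque coincides with
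\[
\Sigma=\bigcup_{z\in U}\W^s_\loc(z),
\]
where $U$ is a small neighborhood of the point in its unstable leaf. In particular, two plaques through a point agree near it. We call the topological hypersurface $\Sigma$ the {\em stable extension} of the plaque. It need not be tangent to $E^u$.

\begin{proposition}\label{p=surface}
The stable extension of a plaque is a $C^\infty$ hypersurface.
\end{proposition}

\begin{proof}
Let $x\in U$ and $y\in\W^s_\loc(x)$; again the estimates are locally uniform in this pair. Use exponential coordinates $(s,w,h)\in E^s\times E^u\times E^c$ at $x_k$. Consider the stable leaves through the $\ell$-ball about $x_k$ in $\W^u(x_k)$, written as graphs $(w,h)=(\gamma(s),h(s))$. Let $S_k(a)$ be the union of their pieces $|s|\le a$. On $S_k(L)$ we have $h=O(\ell^{1+2\eta})$.

Call $k$ {\em good} if $h$ is nearly polynomial for $|s|\le\ell$. Time $0$ is good because the plaque is smooth. Take $p\asymp\log(1/\ell)$ with $\mu^p\le\ell^{-\eta/4}$.

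If $k$ is good, Lemma~\ref{l=extend} gives $h=P(s,w)+O(\ell^K)$ on $S_k(L)$, with $DP=O(\ell^{2\eta})$. Also $f^{-p}S_{k+p}(\ell)\subset S_k(L)$. In coordinates write $f^{-p}=A+R$, where $A$ is the linear part and acts on $E^c$ by a scalar $\lambda$, $|\lambda|\ge\mu^{-p}$. On $S_{k+p}(\ell)$,
\[
h=\lambda^{-1}\bigl[P\bigl(A(s,w)+R^{su}(s,w,h)\bigr)-R^c(s,w,h)\bigr]+O(\ell^{K-1}).
\]
We may replace $R$ by a Taylor polynomial. The main term on the right has $h$-derivative $O(\mu^{3p}\ell)=O(\ell^{1/2})$. Iterating it a bounded number of times, starting from $h=0$, gives a polynomial in $(s,w)$ within $O(\ell^{K-1})$ of $h$. So $k+p$ is good.

After boundedly many steps we reach a good time $n\asymp\log(1/\ell)$ with $d(x_n,y_n)\le\ell^2$. The set $S_n(\ell)$ lies within $O(\ell^K)$ of a graph $h=P(s,w)$. By a degree argument, it projects onto a set containing the ball of radius $\ell/2$ in the $(s,w)$-space.

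Put $\rho=\ell^C$, with $C$ large and independent of $K$. By H\"older continuity of stable holonomy, $\Sigma$ and $f^{-n}S_n(\ell)$ coincide in $B(y,\rho)$. The function $F=(h-P)\circ f^n$ satisfies $|DF|\gtrsim\ell^{C_1}$ and $D^jF=O(\ell^{-C_1j})$ there, with $C_1$ independent of $K$. Taking $C\ge6C_1$ and using the zero set of $F$, we obtain:

\smallskip
$(*)$ For every $K$ and all small $\rho$, in $B(y,\rho)$ the set $\Sigma$ is at Hausdorff distance $O(\rho^K)$ from the graph, over some hyperplane, of a function whose $j$th derivatives are $O(\rho^{-(j-1)/2})$ for $j\ge1$.
\smallskip

In particular $\Sigma$ is $O(\rho^{3/2})$-close to a hyperplane in $B(y,\rho)$, and the hyperplanes for $\rho$ and $\rho/2$ make an angle $O(\rho^{1/2})$. These angles are summable over dyadic scales. So all chords of a small piece of $\Sigma$ are nearly parallel to one hyperplane. By invariance of domain, this piece is a graph over an open subset of it. The graphs in $(*)$ can be rewritten over this fixed hyperplane with the same bounds. Their Taylor polynomials verify the hypothesis of (F4).
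\end{proof}

\section{Finite differences of the transfer function}\label{s=diff}

{\em In this section and the next we assume that $\Phi$ is not $C^\infty$.} By part II of Theorem~\ref{t=W}, $\Phi\in C^\beta$ for some $\beta\in(0,1)$. Fix a nonintegral $b>1$ with $\Phi\notin C^b$. We measure the roughness of $\Phi$ at scale $\delta$ by the $K$-functional
\[
\Omega(\delta)=\inf_{G\in C^b}\bigl(\delta^\beta\|\Phi-G\|_{C^\beta}+\delta^b\|G\|_{C^b}\bigr).
\]
This is an increasing function, and
\begin{equation}\label{e=Omega}
\Omega(t\delta)\le\max\{t^\beta,t^b\}\,\Omega(\delta),\qquad \lim_{\delta\to0}\Omega(\delta)/\delta^b=\infty.
\end{equation}
For the limit, note that the ratio is monotone. If it were bounded, $\Phi$ would be a uniform limit of a bounded sequence in $C^b$.

Choose $a\in(0,1)$ with $\tau^{1-a}\mu^a\le1$. Put $\kappa=a/3$, take an integer $N_0$ with $\kappa(N_0-b)\ge b+1$, and let $N=2N_0$. Below, $\sigma$ denotes a positive exponent that may decrease from line to line.

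An {\em admissible sum at scale $\delta$} is an expression $\sum c_i\Phi(Z(w_i))$ with boundedly many terms, in which
\begin{itemize}
\item $Z$ maps a bounded ball of $\RR^q$ to $M$, with $D^jZ=O(\delta^{1+\kappa(j-1)})$ for $j\ge1$;
\item the weights $c_i$ at the points $w_i$ are bounded and annihilate the polynomials of degree $<N_0$.
\end{itemize}
We call the points $Z(w_i)$ its {\em nodes}.

\begin{lemma}\label{l=sums}
An admissible sum is $O(\Omega(\delta))$. Suppose that two admissible sums have corresponding nodes within $O(\eps\delta)$ and weights within $O(\eps)$, where $\eps\le1$ and any extra nodes have weight $O(\eps)$. Then the sums differ by $O((\eps^\beta+\delta)\Omega(\delta))$.
\end{lemma}

\begin{proof}
Let $y$ be a node. Take a nearly optimal $G$ in the definition of $\Omega(\delta)$ and expand it at $y$. On bounded sets this gives
\[
\Phi(\exp_y\delta\zeta)=P(\zeta)+\psi(\zeta),\qquad \|\psi\|_{C^\beta}=O(\Omega(\delta)),
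\]
where $P$ is a polynomial of degree $<b$ with bounded coefficients. Write $Z=\exp_y\delta\zeta(w)$. The chain rule gives
\[
D^{N_0}(P\circ\zeta)=O(\delta^{\kappa(N_0-b)})=O(\delta\,\Omega(\delta)).
\]
By Taylor's formula, the sum is $\sum c_i\psi(\zeta(w_i))+O(\delta\,\Omega(\delta))$. Both assertions follow.
\end{proof}

For $v\in T_yM$ and $t\in\RR$ define
\[
D(y,v,t)=\Delta_v^N(\Phi\circ\exp_y)(tv).
\]
For bounded $t$ this is an admissible sum at scale $|v|$.

\begin{lemma}\label{l=tilt}
Let $t$ be bounded, and let $v\in T_yM$ and $e\in E^s(y)\oplus E^u(y)$ have length $O(\delta)$. Then $D(fy,Tf\,v,t)$ and $D(y,v+e,t)$ both equal $D(y,v,t)+O(\delta^\sigma\Omega(\delta))$.
\end{lemma}

\begin{proof}
The curves $f(\exp_ytv)$ and $\exp_{fy}(t\,Tf\,v)$ are $O(\delta^2)$-close, and $N$th differences of $\phi$ along $\exp_ytv$ are $O(\delta^N)$. The first assertion thus follows from \eqref{e=coh} and Lemma~\ref{l=sums}.

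For the second we may assume $e\in E^s(y)$. Put $u=\Phi\circ\exp_y$. We claim that for all $v,z$ of length $O(\delta)$,
\begin{equation}\label{e=mixed}
\Delta_e\Delta_v^{N_0}u(z)=O(\delta^\sigma\Omega(\delta)).
\end{equation}
Apply Lemma~\ref{l=weights} to the points $w_j^0=(z+jv)/\delta$ and the weights of an $N_0$th difference. Let $L=\delta^{1-\eta}$. Parametrize the stable leaf through $\exp_y\delta w_i^0$, in the chart $\exp_y$, as
\[
\xi\mapsto L\xi+\delta w_i(\xi),\qquad \xi\in E^s(y),\quad|\xi|\le1,
\]
with $w_i(0)=w_i^0$ and $w_i(\xi)-w_i^0\in E^{cu}(y)$. By (F1), $w_i(\xi)-w_i^0$ and each of its derivatives are $O(\delta^\eta)$. The function
\[
g(\xi)=\sum c_i(w(\xi))\,u(L\xi+\delta w_i(\xi))
\]
has bounded derivatives of each order, by (F2). It is $O(\Omega(\delta))$ by Lemma~\ref{l=sums}. Since $\Omega(\delta)\gtrsim\delta^b$, (F3) with large $J$ gives $Dg=O(\delta^{-\eta/2}\Omega(\delta))$. Hence $g(e/L)-g(0)=O(\delta^{\eta/2}\Omega(\delta))$. Now $g(0)=\Delta_v^{N_0}u(z)$, and Lemma~\ref{l=sums} shows that $g(e/L)=\Delta_v^{N_0}u(z+e)+O(\delta^\sigma\Omega(\delta))$. This proves \eqref{e=mixed}.

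With $T_e$ denoting translation by $e$, we have
\[
\Delta_{v+e}^N=\sum_j\binom Nj\Delta_v^jT_e^j\Delta_e^{N-j}.
\]
Each term with $j<N$ has a factor $\Delta_e\Delta_v^{N_0}$ or $\Delta_e\Delta_e^{N_0}$, so it is covered by \eqref{e=mixed}. In the remaining term, \eqref{e=mixed} lets us discard the translations along $e$.
\end{proof}

\begin{lemma}\label{l=peaks}
There are $\eps>0$ and arbitrarily short nonzero vectors $v\in E^c(y)$, $y\in M$, with $|D(y,v,0)|\ge\eps\,\Omega(|v|)$.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{l=tilt} gives $D(y,v,0)=o(\Omega(\delta))$ uniformly over all $v\in TM$ with $|v|\lesssim\delta$. Embed $M$ in a Euclidean space, let $\pi$ be a smooth retraction onto it, and put $u=\Phi\circ\pi$. Let $\omega(\delta)$ be the supremum of $|\Delta_h^Nu|$ over $|h|\le\delta$ and a small neighborhood of $M$. These differences are admissible sums, so $\omega(\delta)=o(\Omega(\delta))$ by Lemma~\ref{l=sums}.

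Mollify $u$ at the scales $2^{-j}$ by a kernel whose moments of orders $1,\dots,N-1$ vanish, and let $u_j$ be the difference of consecutive mollifications. By Whitney's inequality \cite{Br}, on balls of radius $O(2^{-j})$ the function $u$ is within $O(\omega(C2^{-j}))$ of a polynomial of degree $<N$. So on $M$ we have $\Phi=u_*+\sum_{j\ge j_0}u_j$, with $u_*$ smooth and $\|u_j\|_{C^l}\lesssim2^{jl}\omega(C2^{-j})$.

Take $G=u_*+\sum_{2^{-j}>\delta}u_j$. The usual dyadic estimate of the nonintegral norms $C^\beta$ and $C^b$ gives
\[
\Omega(\delta)\lesssim\delta^b+\sup_j\frac{\omega(C2^{-j})}{\max\{(2^{-j}/\delta)^\beta,(2^{-j}/\delta)^b\}}.
\]
By \eqref{e=Omega}, the terms with $j\ge J$ are an arbitrarily small multiple of $\Omega(\delta)$ once $J$ is large. The other terms are $O(\delta^b)$. Thus $\Omega(\delta)=O(\delta^b)$, contrary to \eqref{e=Omega}.
\end{proof}

\subsection{Transport along stable leaves}
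For $y\in B^s(x)$ and $v\in E^c(x)$, let $H_yv\in E^c(y)$ be the vector, oriented like $v$, for which $|Tf^nH_yv|/|Tf^nv|\to1$. It exists by H\"older continuity of $E^c$, and the convergence is exponential. It depends continuously on $(x,y)$, and $H_{fy}\circ Tf=Tf\circ H_y$.

\begin{proposition}\label{p=transport}
Let $t$ be bounded, and let $v\in E^c(x)$ have small length $\delta>0$. There is a function $g=g_{x,v,t}$ on $B^s(x)$ such that
\begin{equation}\label{e=g}
g(y)=D(y,H_yv,t)+O(\delta^\sigma\Omega(\delta))
\end{equation}
and $\|g\|_{C^j}=O(\Omega(\delta))$ for every $j$.
\end{proposition}

\begin{proof}
We first construct $g$ with the weaker bound $\|g\|_{C^j}=O(1)$, and then improve it.

\medskip\noindent{\bf Step 1. Choice of a time.}
Let $\delta_k=|Tf^kv|$, and let $n$ be the first integer with $\nu_n(x)\le\delta^\kappa\delta_n$. By domination, $n\asymp\log(1/\delta)$. For $k<n$ we have both $\delta_k\le\delta\mu^k$ and $\delta_k<\delta^{-\kappa}\tau^k$. Their geometric mean with weights $a$ and $1-a$ gives
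\begin{equation}\label{e=small}
\delta_k=O(\delta^{2\kappa})\qquad(0\le k\le n).
\end{equation}
Let $\mathsf s(z)$ be the $E^s$-component of $\exp_x^{-1}z$. Let $\mathsf w(z)$ be $\delta_n^{-1}$ times the $E^{cu}$-component of $\exp_{x_n}^{-1}f^nz$. Put $w_c=Tf^nv/\delta_n$.

\medskip\noindent{\bf Step 2. A boundary value problem.}
Fix $y\in B^s(x)$. For bounded $w\in E^{cu}(x_n)$ we look for a point $z$ with
\[
\mathsf s(z)=\mathsf s(y),\qquad\mathsf w(z)=\mathsf w(y)+w,\qquad z_k=\exp_{y_k}(\delta_k\zeta_k)\quad(0\le k\le n).
\]
These are equations for the sequence $\zeta=(\zeta_k)$, to which we give the supremum norm.

Their linear part consists of the recursion $\zeta_{k+1}=(\delta_k/\delta_{k+1})Tf\,\zeta_k$ and two boundary conditions. The recursion contracts $E^s$ forward and $E^u$ backward at exponential rates. On $E^c$ its products are bounded above and below, by bounded distortion along $B^s(x)$. The first boundary condition determines $\zeta_0^s$ from $\zeta_0^{cu}$, and the second determines $\zeta_n^{cu}$ from $\zeta_n^s$ and $w$. The resulting feedback is $O(\tau^n)$. So the linear part has an inverse of norm $O(n)$, and the linear solution with datum $w$ alone has norm $O(|w|)$.

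Rescale by $\zeta'=\delta^\kappa\zeta$ and $w'=\delta^\kappa w$. By \eqref{e=small}, the nonlinear terms and each of their derivatives are $O(\delta^\kappa)$ on $\|\zeta'\|\le1$. As $n\delta^\kappa\to0$, the contraction principle gives a unique solution in this ball for $|w'|$ below a fixed constant, with bounded derivatives in $w'$.

Undoing the rescaling, for bounded $w$ we get a solution $z=Z_y(w)$ that is unique subject to $\|\zeta\|\le\delta^{-\kappa}$. It satisfies $\|\zeta\|=O(1)$, differs from the linear solution by $O(\delta^\kappa)$, and has $D^jZ_y=O(\delta^{1+\kappa(j-1)})$.

The splittings at $x_n$ and $y_n$ differ by $O(\tau^{\theta n})=O(\delta^\sigma)$. So the linear solution with datum $w_c$ has $\delta\zeta_0=H_yv+e+O(\delta^{1+\sigma})$, where $e\in E^s(y)$ and $|e|=O(\delta)$. Consequently, for bounded $t'$,
\begin{equation}\label{e=Z}
Z_y(t'w_c)=\exp_y\bigl(t'(H_yv+e)+O(\delta^{1+\sigma})\bigr).
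\end{equation}

\medskip\noindent{\bf Step 3. Construction of $g$.}
Apply Lemma~\ref{l=weights} to the points $w^0_j=(t+j)w_c$, $0\le j\le N$, with the weights of an $N$th difference. Let $p_i(y)$ be the point of $\W^s_\loc(Z_x(w_i^0))$ with $\mathsf s(p_i(y))=\mathsf s(y)$. Put $w_i(y)=\mathsf w(p_i(y))-\mathsf w(y)$.

By \eqref{e=small} and bounded distortion, $\nu_n(Z_x(w_i^0))\asymp\nu_n(x)$. By (F2) and the choice of $n$, the function $w_i(y)-w_i^0$ and each of its derivatives are therefore $O(\delta^\kappa)$.

We also have $p_i(y)=Z_y(w_i(y))$. This holds at $y=x$. By uniqueness, the sequence $\zeta$ of $p_i(y)$ has norm $O(1)$ whenever it has norm at most $\delta^{-\kappa}$, so the identity persists on the connected set $B^s(x)$. Define
\[
g(y)=\sum_ic_i(w(y))\,\Phi(p_i(y)).
\]
Each $p_i(y)$ moves in a single stable leaf, so $\|g\|_{C^j}=O(1)$ for all $j$. Moreover $g(y)$ is an admissible sum. Lemma~\ref{l=sums} and \eqref{e=Z} compare it with $D(y,H_yv+e,t)$, and Lemma~\ref{l=tilt} then gives \eqref{e=g}.

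\medskip\noindent{\bf Step 4. The bound on derivatives.}
By \eqref{e=g} and Lemma~\ref{l=tilt}, the function $g_{x,v,t}-g_{fx,Tfv,t}\circ f$ is $O(\delta^\sigma\Omega(\delta))$. Its derivatives are bounded and $\Omega(\delta)\gtrsim\delta^b$. So by (F3) it is $O(\Omega(\delta))$ in every $C^j$ norm.

The chain rule, with lower-order terms absorbed by (F3), gives the Lasota--Yorke inequality
\[
\|G\circ f\|_{C^j(B^s(x))}\le2\tau^j\|G\|_{C^j(B^s(fx))}+C_j\|G\|_{C^0}.
\]
Hence $\Lambda(x,v)=\|g_{x,v,t}\|_{C^j}/\Omega(|v|)$ satisfies
\[
\Lambda(x,v)\le2\tau^j\mu^b\Lambda(fx,Tf\,v)+C,\qquad\Lambda(x,v)=O(|v|^{-b}).
\]
Take $j$ so large that $2\tau^j\mu^{2b}\le1/2$. Iterate the first inequality, stopping if $|Tf^kv|$ reaches a fixed small size, where $\Lambda$ is bounded. If it never does, the remainder after $k$ steps is $O(2^{-k}|v|^{-b})$, because $|Tf^kv|\ge\mu^{-k}|v|$. In either case $\Lambda(x,v)=O(1)$.
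\end{proof}

\section{Profiles and plaques: proof of Theorem~\ref{t=main}}\label{s=proof}

Fix a sequence of vectors as in Lemma~\ref{l=peaks}, with lengths $\delta_i\to0$. All limits in $i$ are taken along a fixed nonprincipal ultrafilter.

A {\em probe} is a sequence $(x_i,v_i)$ with $v_i\in E^c(x_i)$ and $|v_i|\asymp\delta_i$. Its {\em location} is $\lim x_i$, and its {\em profile} is
\[
p(t)=\lim D(x_i,v_i,t)/\Omega(\delta_i).
\]
Let $\cA\subset M$ be the set of locations of probes with nonzero profile. By Lemma~\ref{l=peaks}, $\cA\ne\emptyset$.

A nonzero profile is not constant. Indeed, if $p\equiv p_0$, then $D(x_i,Rv_i,0)/\Omega(\delta_i)\to R^Np_0$ for each positive integer $R$. This limit is $O(R^b)$ by Lemma~\ref{l=sums} and \eqref{e=Omega}. Since $N>b$, we get $p_0=0$.

\begin{proposition}\label{p=order}
For each $x\in\cA$ there is a smooth function $g$ on $B^s(x)$ that vanishes to infinite order at no point, and such that $\{g\ne0\}\subset\cA$.
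\end{proposition}

\begin{proof}
Take a probe located at $x$ and a value $t$ with $p(t)\neq0$. By Proposition~\ref{p=transport}, (F1) and the Arzel\`a--Ascoli theorem, the limits
\[
g_n=\lim g_{f^nx_i,\,Tf^nv_i,\,t}/\Omega(\delta_i)
\]
are smooth functions on $B^s(f^nx)$. By \eqref{e=Omega}, $\|g_n\|_{C^j}\le C_j\mu^{bn}$. By Lemma~\ref{l=tilt}, $g_n=g_{n+1}\circ f$. Put $g=g_0$, so that $g(x)=p(t)\ne0$.

If $g(y)\ne0$, choose $y_i\in B^s(x_i)$ tending to $y$. The probe $(y_i,H_{y_i}v_i)$ has nonzero profile by \eqref{e=g}, so $y\in\cA$.

If $g$ vanished to infinite order at $y$, then so would $g_n$ at $f^ny$. This would give $|g(x)|=|g_n(f^nx)|\lesssim\mu^{bn}\tau^{jn}$ for all $j$ and $n$, and hence $g(x)=0$.
\end{proof}

\begin{proposition}\label{p=flat}
Each $x\in\cA$ lies on a plaque contained in $\cA$.
\end{proposition}

\begin{proof}
Take a probe at $x$ with nonzero profile $p$, and choose $\eps>0$ that is not a period of $p$. Let $\rho$ be small. Let $y\in\W^s(x_i)$ and $z\in\W^u(x_i)$ be within leaf distance $\rho$ of $x_i$.

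In the chart $\exp_{x_i}$, the leaves $\W^u_\loc(y)$ and $\W^s_\loc(z)$ are graphs of small slope over $E^u$ and $E^s$. So there are unique points $y'$ and $z'$ on them, at distance $O(\rho)$ from $x_i$, with
\[
z'-y'=\Gamma_i(y,z)\,v_i,\qquad\Gamma_i(y,z)\in\RR.
\]
The function $\Gamma_i$ is continuous and vanishes when $y=x_i$. We claim that if $\rho$ is small enough, then $|\Gamma_i|<\eps$ everywhere, for almost all $i$.

If not, connectedness gives $y_i,z_i$ with $\Gamma_i(y_i,z_i)=\pm\eps$. Transport $v_i$ by $H$ along the two-leg paths from $x_i$ to $y_i'$ and to $z_i'$. This gives two probes, with profiles $p_1$ and $p_2$. By Proposition~\ref{p=transport} and its unstable counterpart, $p_1$ and $p_2$ are within $O(\rho)$ of $p$ on any fixed bounded interval.

In the chart, both transported vectors equal $v_i+o_\rho(1)\delta_i$, where $o_\rho(1)\to0$ as $\rho\to0$. Lemma~\ref{l=sums} therefore gives $p_2(t)=p_1(t\pm\eps)+o_\rho(1)$. Thus $p(t\pm\eps)-p(t)=o_\rho(1)$ on any fixed bounded interval. For small $\rho$ this contradicts the choice of $\eps$, and the claim follows.

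Let $i\to\infty$. Since $v_i\to0$, the leaves $\W^u_\loc(y)$ and $\W^s_\loc(z)$ meet, for all $y\in\W^s(x)$ and $z\in\W^u(x)$ near $x$. Their intersection points form a topological hypersurface with a product structure by stable and unstable leaves. Its points belong to $\cA$, because they are locations of probes whose profiles are close to $p$.

Any two of these points are joined by a short stable arc and a short unstable arc, so the chord between them is nearly parallel to $E^s(x)\oplus E^u(x)$. By invariance of domain, the hypersurface is a graph over an open subset of that space. The graph function is uniformly smooth along the two projected foliations. By (F5) it is smooth. (For this standard use of (F5), due to Kalinin and Sadovskaya, see \cite[Section 2]{LXZ}.)
\end{proof}

Call a point {\em special} if it lies on a plaque in which $\cA$ is dense.

\begin{proposition}\label{p=special}
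If $x$ is special, so is every interior point of $B^s(x)$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the stable extension of the plaque at $x$. It is smooth by Proposition~\ref{p=surface}. Take $x'\in\cA$ in the plaque and near $x$. Let $W$ be the interior of $B^s(x')$, regarded as a Euclidean ball, and let $g$ be given by Proposition~\ref{p=order}. Then $\cA$ is dense in $W$. These sets $W$ are dense in $\Sigma$ near each interior point of $B^s(x)$. So it suffices to prove that $\Sigma$ is tangent to $E^u$ along $W$.

Let $\cC$ be the set of $q\in W$ at which $\W^u(q)$ is tangent to $\Sigma$ to infinite order. It is closed in $W$, by (F1), and contains $x'$. We show that $\cC=W$.

First let $[q,q']\subset W$ be a segment with $q\in\cC$, and with $g\ne0$ on its interior. By Proposition~\ref{p=flat}, each interior point lies on a plaque. Nearby interior points lie on a common plaque, so the stable extensions of all these plaques agree near $W$. Call the common extension $\Sigma'$; it too is smooth. By continuity, the unstable leaves are tangent to $\Sigma'$ to infinite order at every point of $[q,q']$.

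Choose a smooth transversal $\mathcal T$ to $\W^s$ at $q$ containing a neighborhood of $q$ in $\W^u(q)$. The manifolds $\Sigma\cap\mathcal T$ and $\Sigma'\cap\mathcal T$ have the dimension of $\W^u(q)$, and both are tangent to it to infinite order at $q$. So they are tangent to each other to infinite order.

Now let $q''\in W$. A point of $\Sigma$ at distance $\rho$ from $q''$ slides along its stable leaf to a point of $\Sigma\cap\mathcal T$ within $O(\rho^\theta)$ of $q$. That point is within $O(\rho^K)$ of $\Sigma'\cap\mathcal T$, for every $K$. Sliding back, the original point is within $O(\rho^{\theta K})$ of $\Sigma'$. Thus $\Sigma$ and $\Sigma'$ are tangent to infinite order at $q''$, and therefore $[q,q']\subset\cC$.

It follows that a segment which meets $\cC$ and contains only finitely many zeros of $g$ lies in $\cC$. At any $q\in W$, some directional derivative $\partial_e^jg(q)$, $j\ge0$, is nonzero. By Rolle's theorem, a segment near $q$ with direction near $e$ contains at most $j$ zeros of $g$. Any two points close to $q$ are joined by at most two such segments. Hence $\cC$ is open as well as closed, and $\cC=W$.
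\end{proof}

\begin{proof}[Proof of Theorem~\ref{t=main}]
If $\Phi$ is not smooth, there is a special point, by Proposition~\ref{p=flat}. By Proposition~\ref{p=special}, its unstable counterpart and accessibility, every point of $M$ lies on a plaque.

Plaques agree near their common points. So they form an atlas that makes the set $M$ into a Riemannian manifold $M'$ of dimension $\dim M-1$. Every $su$-path is continuous in $M'$, so $M'$ is connected, and hence second countable. Then countably many smooth hypersurfaces cover $M$, which is impossible.
\end{proof}

\section{Loss of regularity: proof of Theorem~\ref{t=loss}}\label{s=loss}

Let $A$ be a hyperbolic automorphism of $\TT^2$ with eigenvalues $0<\nu<1<\nu^{-1}$ and two distinct fixed points $P,Q$. Take $X\in\W^s(P)\cap\W^u(Q)$, and put
\[
K^+=\{P\}\cup\{A^jX:j\ge0\},\qquad K^-=\{Q\}\cup\{A^jX:j<0\},\qquad\lambda=\nu^{-1/(2r)}.
\]
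Let $f(x,h)=(Ax,g_x(h))$ on $\TT^2\times\TT$, where $g_x$ is a smooth family of circle diffeomorphisms such that
\begin{itemize}
\item $\lambda^{-3/2}\le g_x'\le\lambda^{3/2}$;
\item $g_x(h)=\lambda^{\pm1}h$ for $x$ near $K^\pm$ and $h$ near $0$;
\item $g_x$ is a rotation for $x$ outside a small neighborhood of $K^+\cup K^-$.
\end{itemize}
Since $(g_x')^{\pm r}\ge\nu^{3/4}$, the map $f$ is partially hyperbolic and strongly $r$-bunched.

To make $f$ accessible, take a small $su$-rectangle in $\TT^2$ with two opposite vertices at periodic points other than $P$ and $Q$. We may assume that $g_x$ is a rotation near the orbit closures of its four vertices. Choose the angle to be $1/3$ at one nonperiodic vertex and $0$ on the rest of these orbit closures. The holonomy around the rectangle is then a nontrivial rotation. Shrinking the rectangle to a vertex joins this rotation to the identity through holonomies of $su$-loops. So the fiber over that vertex lies in one accessibility class. Every point can be joined to this fiber, so $f$ is accessible.

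Use eigencoordinates $(s,u)$ centered at $X$. Let $\chi$ be a smooth function supported in $[-1,1]^2\times[1,2]$, with $\chi(0,0,3/2)=1$. For a small fixed $\eps$ put
\[
\delta_n=\nu^{2n}\lambda^{-n},\qquad b_n(s,u,h)=\chi\Bigl(\frac s{\eps\nu^n},\frac u{\eps\nu^n},\frac h{\eps\delta_n}\Bigr).
\]
For $|j|\le n$ the map $f^j$ is linear on the support of $b_n$. The bumps $b_n\circ f^{-n}$ and $b_n\circ f^n$ have width at least $\eps\nu^{2n}$ in each coordinate, so their $C^r$ norms are $O(\nu^{-2nr})$. The function
\[
\Phi=\sum_{n\ge1}n^{-2}\nu^{2nr}\sum_{-n<j\le n}b_n\circ f^{-j}
\]
is continuous, and
\[
\phi=\Phi\circ f-\Phi=\sum_{n\ge1}n^{-2}\nu^{2nr}\,(b_n\circ f^n-b_n\circ f^{-n})
\]
is $C^r$.

On the fiber over $X$ only the terms with $j=0$ contribute. They are bumps of height $n^{-2}\nu^{2nr}$ on the disjoint intervals $[\eps\delta_n,2\eps\delta_n]$. If $\Phi\in C^\rho$, Taylor's formula at their endpoints gives $n^{-2}\nu^{2nr}=O(\delta_n^\rho)$. Hence
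\[
\rho\le\frac{2r}{2+1/(2r)}=r-\frac r{4r+1}\le r-\frac15.
\]
In particular, $\Phi$ is not $C^{r-1/6}$.\qed

\section{Final remarks and further questions}

The natural complete statement is that Theorem~\ref{t=main} holds for centers of every dimension. We have not proved this. By Theorem~\ref{t=prop}, it would be enough to find one open set on which $\Phi$ is smooth.

Our proof uses $\dim E^c=1$ in two essential ways. In Proposition~\ref{p=transport}, a single number $\delta_k$ describes the center scale along an orbit. In Proposition~\ref{p=flat}, a nonzero profile detects every failure of a quadrilateral to close. In higher dimensions a profile can be constant in the direction of that failure.

Theorem~\ref{t=loss} leaves open the exact loss of regularity for $C^r$ data, in terms of the center and strong rates. We also do not know whether real analytic data in Theorem~\ref{t=main} give a real analytic solution.

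\end{document}
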